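\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.2cm,right=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Eo}{\mathbb E^{\omega}}
\newcommand{\Po}{\mathbb P^{\omega}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\begin{document}

\title{Real zeroes of Hecke cusp forms of large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic Hecke cusp form of weight $k$ for $\mathrm{SL}_2(\Z)$. Its real zeroes are those lying on the three geodesic segments about which its zero set is symmetric. Ghosh and Sarnak predicted that their number has order $\sqrt k\log k$. We prove that this is the order of the average over the forms of weight $K\le k\le 2K$, and that the lower bound holds for almost all of these forms. On each fixed compact piece of the three segments, the average number of zeroes has order $\sqrt K$. All results are unconditional.
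\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Let $k$ be a large even integer and let $\cH_k$ be the set of cuspidal Hecke eigenforms of weight $k$ for $\mathrm{SL}_2(\Z)$, written as
\[
f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e(nz),\qquad \lambda_f(1)=1,\qquad e(z)=\ee^{2\pi iz}.
\]
Both $|\cH_k|$ and the number of zeroes of $f$ on the modular surface equal $k/12+O(1)$. Rankin and Swinnerton-Dyer~\cite{RSD} showed that the zeroes of the Eisenstein series in the standard fundamental domain lie on the unit circle. Cuspidal eigenforms behave very differently. By the work of Rudnick~\cite{Ru} and of Holowinsky and Soundararajan~\cite{HS}, their zeroes become equidistributed with respect to hyperbolic area as $k\to\infty$.

In this respect $f$ resembles a random analytic function. When such a function has real coefficients, one also asks how many zeroes lie on its axis of symmetry. For polynomials with centered i.i.d.\ coefficients of finite variance, Ibragimov and Maslova~\cite{IM} showed that the leading term of the mean does not depend on the distribution. Flasche and Kabluchko~\cite{FK} proved, under the same moment assumption, a square root law for the spherical, flat and hyperbolic ensembles. Here we adapt their approach to Hecke eigenforms, whose coefficients are not independent.

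\subsection{Three geodesic segments}
The numbers $\lambda_f(n)$ are real. Hence the zero set of $f$ is symmetric about
\[
\delta_1=\{iy:y\ge1\},\qquad \delta_2=\{\tfrac12+iy:y\ge\tfrac{\sqrt3}2\},\qquad \delta_3=\{\ee^{i\theta}:\tfrac\pi3\le\theta\le\tfrac\pi2\}.
\]
Let $Z_j(f)$ be the number of zeroes on $\delta_j$, counted with multiplicity, and put $Z(f)=Z_1(f)+Z_2(f)+Z_3(f)$. Ghosh and Sarnak~\cite{GS} called these zeroes \emph{real}. On the basis of a Gaussian model they predicted that $Z(f)$ has order $\sqrt k\log k$.

They proved $Z(f)\gg_\eps k^{1/4-1/80-\eps}$ for every $f$, and Matom\"aki~\cite{Ma} raised the exponent to $1/4-\eps$. Lester, Matom\"aki and Radziwi\l\l~\cite{LMR} obtained $k^{1/2-\eps}$ under the Lindel\"of hypothesis. They also showed, unconditionally, that all but a proportion $\eta$ of the forms in $\cH_k$ have $\gg_\eta\sqrt{k/\log k}$ zeroes on each of $\delta_1,\delta_2$. All these zeroes are found above the height $\sqrt{k\log k}$, where $f$ has only $O(\sqrt{k/\log k})$ zeroes of any kind. In the other direction, equidistribution gives $Z(f)=o(k)$. We know of no earlier upper bound near $\sqrt k$, even on average.

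\subsection{Normalization}
The map $z\mapsto1/(1-z)$ belongs to $\mathrm{SL}_2(\Z)$ and sends $\delta_3$ to $\{\frac12+iy:\frac12\le y\le\frac{\sqrt3}2\}$. It therefore suffices to study the half-lines $\{x_0+iy:y\ge\frac12\}$ with $x_0\in\{0,\frac12\}$. Put
\[
\nu=k-1,\qquad \varphi(u)=u-1-\log u,\qquad w_\nu(u)=\ee^{-\nu\varphi(u)/2},
\]
and describe the height $y$ by the parameter $M=\nu/(4\pi y)$. Then
\begin{equation}\label{eq:Phi}
f(x+iy)=(M/\ee)^{\nu/2}\,\Phi(x,M),\qquad \Phi(x,M):=\sum_{n\ge1}\lambda_f(n)\,w_\nu(n/M)\,e(nx).
\end{equation}
The function $\Phi(x_0,\cdot)$ is real. The sum is concentrated on $|n-M|\ll M/\sqrt k$, so it has many significant terms when $y$ is well below $\sqrt k$.

Suppose for a moment that the $\lambda_f(n)$ were independent Gaussians. At such heights, the normalized process $t\mapsto\Phi(x_0,M(1+t/\sqrt\nu))$ would then approach the stationary Gaussian process with covariance $\ee^{-t^2/8}$, one of the limit processes of~\cite{FK}. This suggests $\sqrt k/(2\pi)$ zeroes per unit of hyperbolic length, up to the height $\sqrt k$. We use this only as motivation.

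\subsection{Main results}
Let $\cH(K)$ be the union of the sets $\cH_k$ with $K\le k\le2K$. We write $\PP$ and $\E$ for the uniform probability and expectation on $\cH(K)$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for all large $K$,
\begin{equation}\label{eq:upper}
\E Z(f)\le C\sqrt K\log K
\end{equation}
and
\begin{equation}\label{eq:lower}
\PP\big[\min\{Z_1(f),Z_2(f)\}\ge c\sqrt K\log K\big]\ge1-CK^{-1/1000}.
\end{equation}
\end{theorem}

With Markov's inequality, this gives the predicted order of magnitude in mean and in probability.

\begin{corollary}
We have $\E Z(f)\asymp\sqrt K\log K$. If $A(K)\to\infty$ arbitrarily slowly, then almost all $f\in\cH(K)$ satisfy
\[
c\sqrt K\log K\le Z(f)\le A(K)\sqrt K\log K.
\]
\end{corollary}

The next result is local. It applies in particular to the arc $\delta_3$.

\begin{theorem}\label{thm:compact}
Let $\gamma$ be a fixed compact subarc of positive length of $\delta_1$, $\delta_2$ or $\delta_3$. The average number of zeroes of $f\in\cH(K)$ on $\gamma$ is $\asymp_\gamma\sqrt K$. A proportion $\gg_\gamma1$ of these forms have $\gg_\gamma\sqrt K$ zeroes on $\gamma$.
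\end{theorem}

Without averaging over the weight, we improve the total count of~\cite{LMR} by a factor $(\log k)^{3/2}$.

\begin{theorem}\label{thm:single}
For every $\eta>0$ there is $c(\eta)>0$ such that, for all large even $k$, at least $(1-\eta)|\cH_k|$ forms $f\in\cH_k$ satisfy $\min\{Z_1(f),Z_2(f)\}\ge c(\eta)\sqrt k\log k$.
\end{theorem}

All the lower bounds are obtained from sign changes, so they count distinct zeroes.

\subsection{Method of proof}
As in~\cite{FK}, we cut the geodesic into windows of length about $k^{-1/2}$ and aim at a bounded mean number of zeroes in each. The principle we take from that paper, which goes back to~\cite{IM}, is that many zeroes in a window force small values, and that small values are improbable. In~\cite{FK} the second step uses the characteristic function of the value at one point. No such tool is available here, because at bounded height the trace formula controls only four moments.

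We therefore let the window grow, and look for a value of normal size in a \emph{two-dimensional} box. Suppose that the sides of the box are $\ell$ windows long. Four moments show that $\Phi$ is small on the whole box with probability roughly $\ell^{-2}$ (Section~\ref{sec:small}). If it is not small, the box contains $O(\ell^2)$ zeroes, which is $O(\ell)$ per window. The sum of $\ell\cdot\ell^{-2}$ over dyadic $\ell$ converges, and this bounds the mean (Section~\ref{sec:count}). For the lower bounds, second and fourth moments of Gaussian size replace the functional limit theorem of~\cite{FK} (Section~\ref{sec:moments}).

\subsection{Comments}
Our results concern the order of magnitude for average and typical forms. We do not obtain an asymptotic constant or a bound for every form. The upper bound needs the average over $k$, and we cannot replace $A(K)$ in the corollary by a constant.

Estimating the variance of the mass of $f$ by Petersson's formula, averaged over the weight, is due to Luo and Sarnak~\cite{LS}. See Khan~\cite{Kh} for the fourth moment on average and Zenz~\cite{Ze} for the mass on the imaginary axis. What we need is a variance bound, free of factors $K^\eps$, at all scales down to $K^{-1/2}$. Detecting sign changes by comparing $|\int\Phi|$ with $\int|\Phi|$ is the classical device of Hardy and Littlewood. It was applied to Maass forms in~\cite{GRS}.

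\subsection{Notation}
The parameter $K$ is always large. The letters $c,C$ stand for positive constants whose values may vary, and $\eps>0$ is arbitrarily small. We write $\lambda=\lambda_f$, denote the divisor function by $\tau$, and put $\kappa(t)=(1+|t|)^{-4}$. We use Deligne's bound $|\lambda(n)|\le\tau(n)$ and the Hecke relation
\begin{equation}\label{eq:Hecke}
\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\lambda(mn/d^2).
\end{equation}
For a quantity $b_\nu$ depending smoothly on $\nu\in[K/2,3K]$, let
\[
b^*=\max_{0\le j\le6}\ \sup_\nu\big|(K\partial_\nu)^jb_\nu\big|.
\]
Finally, $Z_f(I)$ is the number of zeroes of $f$ on the line $x=x_0$ whose parameter $M$ lies in $I$.

\section{Moments and sign changes in small windows}\label{sec:moments}

\subsection{Harmonic averages}
Let $\mathcal L_f=L(1,\mathrm{sym}^2f)$ and $\omega_f=2\pi^2/(\nu\mathcal L_f)$. Fix a smooth function $G\ge0$, not identically zero, supported in $[1/2,3]$. Let $\Po$ be the probability measure that gives $f\in\cH_k$ a mass proportional to $G(\nu/K)\omega_f$. Except in the proof of the lower bound in Theorem~\ref{thm:compact}, we take $G=1$ on $[3/4,2]$. For a single weight we put $K=k$ and write $\Po_k$ for the probability measure on $\cH_k$ proportional to $\omega_f$.

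The proofs of Lemmas~\ref{lem:orth}--\ref{lem:single} are postponed to Section~\ref{sec:aux}.

\begin{lemma}\label{lem:orth}
For finitely many complex coefficients $c_\nu(q)$, smooth in $\nu$, put
\[
S_\nu=\sum_q|c_\nu(q)|^2,\qquad \mathcal R=K^{-3}\Big(\sum_q\sqrt q\,c^*(q)\Big)^2.
\]
Then
\[
\tfrac12\inf_\nu S_\nu-C\mathcal R\le\Eo\Big|\sum_qc_\nu(q)\lambda(q)\Big|^2\le2\sup_\nu S_\nu+C\mathcal R.
\]
\end{lemma}

\begin{lemma}\label{lem:weights}
Let $\mathcal A\subset\cH(K)$. Then $\Po[\mathcal A]\ll\PP[\mathcal A]^{1/2}$. If $G=1$ on $[3/4,2]$, then
\[
\PP[\mathcal A]\ll A\,\Po[\mathcal A]+A^{-8}\qquad\text{for all }A\ge1.
\]
The last bound also holds for the uniform measure on $\cH_k$ and $\Po_k$.
\end{lemma}

\subsection{The truncated sum}
From now on, unless stated otherwise,
\[
K/2\le\nu\le3K,\qquad \sqrt K\le N\le K,\qquad H=N/\sqrt K,\qquad \cN=[N/2,4N].
\]
An interval of length $H$ near $M=N$ has hyperbolic length about $K^{-1/2}$. Note that $1\le H^2\le N$.

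For $M\in[3N/4,3N]$, let $\Psi(x,M)$ be the part of the sum in~\eqref{eq:Phi} with $n\in\cN$. Since $\varphi(u)\gg1+u$ outside $[2/3,4/3]$, we have $\Phi=\Psi+O(\ee^{-cK})$. Both functions are $O(K^2)$, so they are interchangeable in all moment estimates below. For $t\in\cN$ we have $K\varphi(t/M)\asymp(t-M)^2/H^2$. Consequently,
\begin{equation}\label{eq:w}
w(t/M)^*\ll\ee^{-c(t-M)^2/H^2},\qquad \sum_{n\in\cN}w_\nu(n/M)^2\asymp\int_\cN w_\nu(t/M)^2\dd t\asymp H.
\end{equation}
Lemma~\ref{lem:orth}, with $\mathcal R\ll K^{-3}NH^2\le1/K$, now gives
\begin{equation}\label{eq:second}
\Eo|\Phi(x,M)|^2\asymp H.
\end{equation}

\subsection{Quadratic and quartic forms in the eigenvalues}
In the next two lemmas, $N'\in[N,2N]$ and $1\le L\le N$. The first deals with off-diagonal terms.

\begin{lemma}\label{lem:off}
Let $0<h\le L$ and $hL\le N$. If $b^*(m,n)\ll\kappa(\frac{n-N'}L)\kappa(\frac{n-m}h)$, then
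\[
\Eo\Big|\sum_{m,n\in\cN,\ m<n}b_\nu(m,n)\lambda(m)\lambda(n)\Big|^2\ll hL.
\]
\end{lemma}

The diagonal terms are compared with an initial average of the squared eigenvalues. Put
\[
\rho_B=\frac1B\sum_{n\le B}\lambda(n)^2,\qquad \Theta(N',L)=1+\frac1L\sum_{n\in\cN}\kappa\Big(\frac{n-N'}L\Big)\tau(n).
\]

\begin{lemma}\label{lem:diag}
Let $b_\nu:\cN\to\R$ have total variation $O(1)$, uniformly in $\nu$, and suppose that $b^*(t)\ll\kappa(\frac{t-N'}L)$. Put $\mu_\nu=L^{-1}\int_\cN b_\nu$. For $1\le B\le K$,
\begin{equation}\label{eq:diag}
\Eo\Big|\frac1L\sum_{n\in\cN}b_\nu(n)\lambda(n)^2-\mu_\nu\rho_B\Big|^2\ll\frac1B+\frac{\Theta(N',L)}L+\frac{\log^2K}K.
\end{equation}
For $3\le B\le K$,
\begin{equation}\label{eq:rho}
\Po\Big[\rho_B\le\frac1{4\log B}\Big]\ll(\log B)^2\cdot\frac1B.
\end{equation}
\end{lemma}

Call a tuple \emph{unpaired} if some entry occurs in it exactly once. Put $\Delta=K^{1/90}$.

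\begin{lemma}\label{lem:unpaired}
Let $N\le K^{51/100}$ and $r\in\{2,4\}$. Let $\mathcal T$ be the set of unpaired tuples $\mathbf n=(n_1,\dots,n_r)$ of integers in $\cN$ with diameter at most $\Delta$. If $b^*(\mathbf n)\ll1/N$, then
\[
\Eo\Big|\sum_{\mathbf n\in\mathcal T}b_\nu(\mathbf n)\lambda(n_1)\cdots\lambda(n_r)\Big|^2\ll K^{-1/25}.
\]
\end{lemma}

\begin{lemma}\label{lem:single}
Let $K=k$ and $N\le K^{51/100}$. The following remain true for $\Po_k$: Lemma~\ref{lem:off} with $h=L=H$; Lemma~\ref{lem:diag} for $B\le4N$, with $1/B$ replaced by $1/B+K^{-1/4}$ in both bounds; and Lemma~\ref{lem:unpaired} with $r=2$.
\end{lemma}

We record two special cases. Let $H\ge K^{1/200}$ and $M\in[N,2N]$, and put
\[
D(M)=\sum_{n\in\cN}\lambda(n)^2w_\nu(n/M)^2,\qquad \mu_\nu(M)=\frac1H\int_\cN w_\nu(t/M)^2\dd t\asymp1.
\]
Apply Lemmas~\ref{lem:off} and~\ref{lem:diag} with $N'=M$ and $h=L=H$. Their hypotheses follow from~\eqref{eq:w} and the unimodality of $w_\nu$. Since $\Theta\ll K^\eps$, we get
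\begin{align}
\Eo\big(\Psi(x_0,M)^2-D(M)\big)^2&\ll H^2,\label{eq:off-point}\\
\Eo\big(D(M)/H-\mu_\nu(M)\rho_B\big)^2&\ll1/B+K^{-1/250}.\label{eq:diag-point}
\end{align}

\subsection{From moments to sign changes}
In the rest of this section, $\Phi$ and $\Psi$ are restricted to $x=x_0\in\{0,\frac12\}$, so that $e(nx_0)=\pm1$. Fix $T\ge1$. Divide an interval $U\subset[N,2N]$ of length $\asymp N$ into $J$ \emph{windows} of equal length, lying between $TH$ and $2TH$. Thus $J\asymp\sqrt K/T$. For a function $X$ on $U$, let $\av X$ be its mean over $U$. Let $\overline X$ be the step function formed by its means over the windows.

\begin{lemma}\label{lem:sign}
Let $X$ be a continuous real function on $U$, possibly random. Suppose that
\[
\E\av{X^2}=\sigma^2>0,\qquad \E\av{X^4}\le A\sigma^4,\qquad \E\av{\overline X^2}\le\frac{\sigma^2}{4A},
\]
where $\E$ refers to any probability measure. Then the expected number of windows on which $X$ takes both signs is at least $J/(4A)$.
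\end{lemma}

\begin{proof}
Let $\theta J$ be this expected number. H\"older's inequality gives $\E\av{|X|}\ge\sigma/\sqrt A$. On a window where $X$ does not change sign, the mean of $|X|$ equals $|\overline X|$. By the Cauchy--Schwarz inequality,
\[
\frac\sigma{\sqrt A}\le\E\av{|\overline X|}+\sigma\sqrt\theta\le\frac\sigma{2\sqrt A}+\sigma\sqrt\theta.\qedhere
\]
\end{proof}

On a window $I$ we have $\overline\Psi=\sum_{n\in\cN}e(nx_0)\lambda(n)v_\nu(n,I)$, where $v_\nu(n,I)$ is the mean of $w_\nu(n/M)$ over $M\in I$. By~\eqref{eq:w},
\begin{equation}\label{eq:v}
v^*(n,I)\ll T^{-1}\exp\big(-c\operatorname{dist}(n,I)^2/H^2\big),
\end{equation}
with constants independent of $T$.

\subsection{The moments of a typical form}

\begin{lemma}\label{lem:typical}
Let $K^{1/200}\le H\le K^{1/100}$, $U=[N,2N]$ and $\rho=\rho_{4N}$, and let $K\ge K_0(T)$. Outside an event of $\Po$-probability $O(K^{-1/500})$, we have $\rho>0$ and
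\begin{gather}
\av{\Phi^2}\asymp H\rho,\qquad \av{\overline\Phi^2}\ll H\rho/T,\qquad \av{D^2}\ll H^2\rho^2,\label{eq:typ1}\\
\av{\Phi^4}\ll H^2\rho^2.\label{eq:typ2}
\end{gather}
The implied constants are absolute. The assertion about~\eqref{eq:typ1} also holds for $\Po_k$.
\end{lemma}

\begin{proof}
\step{Unpaired terms.} Expand $\av{\Psi^2}/H$, $\av{\overline\Psi^2}/H$ and $\av{\Psi^4}/H^2$ as sums over pairs and quadruples. By~\eqref{eq:w} and~\eqref{eq:v}, all coefficients satisfy $b^*\ll1/N$. The tuples of diameter greater than $\Delta$ contribute $O(K^{-10})$, because $\Delta/H\ge K^{1/900}$. By Lemma~\ref{lem:unpaired} and Chebyshev's inequality, the unpaired parts of all three sums are therefore $O(K^{-1/100})$, outside an event of probability $O(K^{-1/50})$.

\step{Remaining terms.} Put $R(M)=D(M)/H-\mu_\nu(M)\rho$. By~\eqref{eq:diag-point} and~\eqref{eq:rho}, outside an event of probability $O(K^{-1/500})$ we have
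\[
\av{R^2}\le K^{-1/500},\qquad \rho\ge\frac1{4\log K}.
\]
Then $\av D\asymp H\rho$ and $\av{D^2}\ll H^2\rho^2$. The diagonal part of $\av{\Psi^2}$ is $\av D$. By~\eqref{eq:v}, the diagonal part of $\av{\overline\Psi^2}$ is
\[
\frac1J\sum_{n\in\cN}\lambda(n)^2\sum_Iv_\nu(n,I)^2\ll\frac{TH}N\cdot\frac{N\rho}{T^2}=\frac{H\rho}T.
\]
A quadruple that is not unpaired consists of two equal pairs, so these quadruples contribute at most $3\av{D^2}$ to $\av{\Psi^4}$. The errors $O(K^{-1/100})$ are negligible compared with $\rho/T$ and $\rho^2$. This proves~\eqref{eq:typ1} and~\eqref{eq:typ2}.

The proof of~\eqref{eq:typ1} used Lemma~\ref{lem:unpaired} only for $r=2$. By Lemma~\ref{lem:single}, it applies to $\Po_k$ as well.
\end{proof}

\subsection{Proof of the lower bounds}
Call a power of two $N$ \emph{admissible} if $K^{1/200}\le H\le K^{1/100}$. There are $\asymp\log K$ admissible values. The corresponding intervals $[N,2N]$ describe non-overlapping parts of $\delta_1$ if $x_0=0$, and of $\delta_2$ if $x_0=\frac12$.

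\begin{proof}[Proof of~\eqref{eq:lower}]
Suppose that~\eqref{eq:typ1} and~\eqref{eq:typ2} hold, with $T$ a sufficiently large absolute constant. Then Lemma~\ref{lem:sign} applies to the non-random function $\Phi$, with an absolute $A$, and gives $Z_f([N,2N])\gg\sqrt K$. This holds for all admissible $N$ and both values of $x_0$, outside an event of $\Po$-probability $O(K^{-1/500}\log K)$. By Lemma~\ref{lem:weights}, applied with $A=K^{1/5000}$, the $\PP$-probability of that event is $O(K^{-1/1000})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
We work with $\Po_k$. By Lemma~\ref{lem:single}, the bounds~\eqref{eq:off-point} and~\eqref{eq:diag-point} remain valid for admissible $N$ and $B\le4N$. Fix $\eta'>0$ and an admissible $N$.

Comparing~\eqref{eq:diag-point} for a fixed $B$ and for $4N$ gives $\Eo_k(\rho-\rho_B)^2\ll1/B+o(1)$. Together with~\eqref{eq:rho}, this shows that for a large $B=B(\eta')$ we have $\rho\ge1/(8\log B)$ with probability at least $1-\eta'$. By~\eqref{eq:off-point}, we have $\av{(\Psi^2-D)^2}\le CH^2/\eta'$ with probability at least $1-\eta'$. On these two events and~\eqref{eq:typ1}, the inequality $\Psi^4\le2D^2+2(\Psi^2-D)^2$ yields
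\[
\av{\Phi^4}\le A\av{\Phi^2}^2,
\]
where $A=A(\eta')$ does not depend on $T$.

Now choose $T$ large in terms of $A$. Lemma~\ref{lem:sign} gives $Z_f([N,2N])\gg_{\eta'}\sqrt k$ with probability at least $1-3\eta'$. By Markov's inequality, with probability at least $1-6\eta'$ this holds for at least half of the admissible $N$. Apply this to both values of $x_0$. If $\eta'$ is small enough in terms of $\eta$, Lemma~\ref{lem:weights} completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:compact}]
We may assume that $\gamma=\{x_0+iy:y_1\le y\le y_2\}$ with $\frac12\le y_1<y_2$. Constants may now depend on $\gamma$. Choose $0<\theta<1$ with $(1+\theta)^2y_1\le y_2$, take $G$ supported in $[1,1+\theta]$, and put
\[
N=\frac{(1+\theta)K}{4\pi y_2},\qquad U=[N,(1+\theta)N].
\]
For $\nu/K\in[1,1+\theta]$ and $M\in U$, the height $\nu/(4\pi M)$ lies in $[y_1,y_2]$.

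By~\eqref{eq:second}, $\Eo\av{\Phi^2}\asymp H$. By~\eqref{eq:off-point} and by~\eqref{eq:diag-point} with $B=1$, $\Eo\av{\Phi^4}\ll H^2$. By Lemma~\ref{lem:orth} and~\eqref{eq:v}, $\Eo\av{\overline\Phi^2}\ll H/T+1/K$. For a large constant $T$, Lemma~\ref{lem:sign} shows that the expected number of windows with a sign change is $\gg J$. This number never exceeds $J$, so it is $\gg J\asymp\sqrt K$ with $\Po$-probability $\gg1$. By the first part of Lemma~\ref{lem:weights}, the $\PP$-probability is also $\gg1$.
\end{proof}

\subsection{Proof of the upper bounds assuming the dyadic estimates}
We use Lemmas~\ref{lem:mean} and~\ref{lem:crude} of the next section. For $f\in\cH(K)$ and $y\ge\frac12$ we have $M\le K$, and there are no zeroes with $M\le\frac12$. Cover $[\frac12,K]$ by intervals $[N,2N]$, where $N$ is a power of two. By Lemma~\ref{lem:crude}, those with $N\le\sqrt K\log K$ contain $O(\sqrt K\log K)$ zeroes in total. By Lemma~\ref{lem:mean}, the others contribute to the mean
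\[
\ll\sqrt K\sum_{\sqrt K\log K<N\le K}\Big(1+\frac{\log K}{\sqrt H}\Big)\ll\sqrt K\log K.
\]
This proves~\eqref{eq:upper}. A fixed compact arc meets only $O_\gamma(1)$ of these intervals, all with $H\asymp_\gamma\sqrt K$. This gives the upper bound in Theorem~\ref{thm:compact}.\qed

\section{The mean number of zeroes in a dyadic range}\label{sec:count}

\subsection{Statement of the main lemmas}
In this section $N$ is a power of two. Our goal is the following estimate.

\begin{lemma}\label{lem:mean}
For $\sqrt K\le N\le K$,
\[
\E Z_f([N,2N])\ll\sqrt K\Big(1+\frac{\log K}{\sqrt H}\Big).
\]
\end{lemma}

It will follow from three statements. The first holds for every form.

\begin{lemma}\label{lem:crude}
Let $f\in\cH(K)$. For $\frac12\le N\le K$ we have $Z_f([N,2N])\ll N$. Moreover, $Z_f((0,\frac12])=0$.
\end{lemma}

Let $\ell_0$ be a large absolute constant. Consider the closed intervals $I$ obtained by bisecting $[N,2N]$ at least ten times, down to the last level at which the length is at least $\ell_0H$. For such an interval we write
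\[
I=[N',N'+L],\qquad L=\ell H,\qquad \xi=L/N=\ell/\sqrt K.
\]
Thus $\ell\ge\ell_0$ and $\xi\le2^{-10}$. We attach to $I$ two boxes in the $(x,M)$-plane, which do not depend on $k$:
\begin{align*}
\mathcal B_I&=\{|x-x_0|\le\ell/H,\ M\in I\},\\
\mathcal B_I^+&=\{|x-x_0|\le50\ell/H,\ |N'/M-1|\le200\xi\}.
\end{align*}
On $\mathcal B_I^+$ we have $M\in[3N/4,3N]$. Call $I$ \emph{good} for $f$ if $\max_{\mathcal B_I}|\Phi|^2\ge H/\ell$ and the mean of $|\Phi|^2$ over $\mathcal B_I^+$ is at most $\ell^2H$. Otherwise call it \emph{bad}.

\begin{lemma}\label{lem:good}
If $I$ is good for $f\in\cH(K)$, then $Z_f(I)\ll\ell\min\{\ell,H\}$.
\end{lemma}

\begin{lemma}\label{lem:bad}
We have
\[
\PP[I\text{ is bad}]\ll\sqrt\ell\,\Big(\frac1{\ell^2}+\frac{\Theta(N',L)}{\ell H}\Big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mean} given Lemmas~\ref{lem:crude}--\ref{lem:bad}]
There are $O(\sqrt K)$ intervals at the finest level, and each good one contains $O(1)$ zeroes. Starting from a bad one, pass to its successive ancestors. If a good ancestor is met, then the first such ancestor has a bad child, and we charge its zeroes to that child. Otherwise we reach a bad interval with $\xi=2^{-10}$. For that interval $\ell\min\{\ell,H\}\asymp N$, and Lemma~\ref{lem:crude} bounds its zeroes. Hence
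\[
Z_f([N,2N])\ll\sqrt K+\sum_{I\text{ bad}}\ell_I\min\{\ell_I,H\},
\]
where $\ell_I=|I|/H$.

At scale $\ell$ there are $\sqrt K/\ell$ intervals. The sum of $\Theta(N',L)$ over them is
\[
\ll\frac{\sqrt K}\ell+\frac1L\sum_{n\le4N}\tau(n)\ll\frac{\sqrt K}\ell\log K.
\]
The scales form a geometric progression, so Lemma~\ref{lem:bad} gives
\[
\E Z_f([N,2N])\ll\sqrt K+\sqrt K\sum_\ell\min\{\ell,H\}\Big(\frac1{\ell^{3/2}}+\frac{\log K}{H\sqrt\ell}\Big)\ll\sqrt K\Big(1+\frac{\log K}{\sqrt H}\Big).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:crude}}
If $M\le\frac12$, then $2\pi y\ge\nu$, and so
\[
|f(z)e(-z)-1|\le\sum_{n\ge2}n^{1+\nu/2}\ee^{-\nu(n-1)}<1.
\]
This proves the second claim.

For the first, \eqref{eq:Hecke} gives $\lambda(4N)^2-\lambda(2N)\lambda(8N)=1$. Hence $|\lambda(M_1)|\ge\frac12$ for some $M_1\in\{2N,4N,8N\}$. Since $w_\nu(1)=1$, the number $\lambda(M_1)$ is a Fourier coefficient of $\Phi(\cdot,M_1)$. So there is $x_1$ with $|x_1-x_0|\le1$ and $|\Phi(x_1,M_1)|\ge\frac12$. Let $z_1=x_1+i\nu/(4\pi M_1)$, a point of height $\asymp K/N$.

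The zeroes counted by $Z_f([N,2N])$, and their translates by integers of modulus at most $K/N$, lie within an absolutely bounded hyperbolic distance $R$ of $z_1$. On the hyperbolic disk of radius $R+1$ about $z_1$ we have $M\asymp M_1$ and $|\Phi|\ll K^2$. By~\eqref{eq:Phi}, $|f|\le\ee^{CK}|f(z_1)|$ there. Jensen's formula in the disk model shows that the disk of radius $R$ contains $O(K)$ zeroes. Each zero that we want to count occurs in it at least $K/N$ times.\qed

\subsection{Proof of Lemma~\ref{lem:good}}
Let $y_0=\nu/(4\pi N')$. Then
\begin{equation}\label{eq:y0}
\frac\ell{16\pi H}\le\xi y_0\le\frac{3\ell}{4\pi H}.
\end{equation}
For $|\zeta|\le200\xi\le\frac15$, define the analytic function
\[
g(\zeta)=(N'/\ee)^{-\nu/2}\,\ee^{-i\nu\zeta/2}f(x_0+iy_0+y_0\zeta).
\]
The point $\zeta=s+it$ corresponds to $x=x_0+y_0s$ and $M=N'/(1+t)$. By~\eqref{eq:Phi},
\[
|g(\zeta)|^2=\ee^{\nu\varphi(1+t)}|\Phi(x,M)|^2,\qquad 0\le\nu\varphi(1+t)\ll\ell^2.
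\]

By~\eqref{eq:y0}, the box $\mathcal B_I$ lies in the disk $|\zeta|\le52\xi$. So this disk contains a point $\zeta_*$ with $|g(\zeta_*)|^2\ge H/\ell$. The disk $|\zeta|\le200\xi$ lies in $\mathcal B_I^+$. In $(x,M)$-coordinates it fills a proportion $\gg1$ of that box, and the Jacobian varies only by a bounded factor. The sub-mean value inequality therefore gives
\[
\max_{|\zeta|\le160\xi}|g|^2\ll\xi^{-2}\int_{|\zeta|\le200\xi}|g|^2\dd s\dd t\ll\ee^{C\ell^2}\ell^2H.
\]
Apply Jensen's formula to the circles of radii $54\xi$ and $108\xi$ about $\zeta_*$. It shows that $g$ has $O(\ell^2)$ zeroes in $|\zeta|\le2\xi$.

This last disk contains every zero counted by $Z_f(I)$, together with its translates by the integers of modulus at most $\xi y_0$. By~\eqref{eq:y0}, there are $\gg\max\{1,\ell/H\}$ such integers. Hence $Z_f(I)\ll\ell^2/\max\{1,\ell/H\}=\ell\min\{\ell,H\}$.\qed

\subsection{Proof of Lemma~\ref{lem:bad}}
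By~\eqref{eq:second} and Markov's inequality, the mean of $|\Phi|^2$ over $\mathcal B_I^+$ exceeds $\ell^2H$ with $\Po$-probability $O(\ell^{-2})$. The other way of being bad is treated in Lemma~\ref{lem:small} below. Add the two bounds and apply Lemma~\ref{lem:weights} with $A=\ell^{1/4}$. Since $\ell^{1/4}(\log\ell)^4\ll\sqrt\ell$, the claim follows.\qed

\section{Estimating the probability that $\Phi$ is small on a box}\label{sec:small}

We keep the notation of Section~\ref{sec:count}.

\begin{lemma}\label{lem:small}
If $\ell_0$ is sufficiently large, then
\[
\Po\Big[\max_{\mathcal B_I}|\Phi|^2<\frac H\ell\Big]\ll(\log\ell)^4\Big(\frac1{\ell^2}+\frac{\Theta(N',L)}{\ell H}\Big).
\]
\end{lemma}

\begin{proof}
Put $h=H/\ell$, so that $h\le L$ and $hL=H^2\le N$. Fix a smooth even function $\psi\ge0$, supported in $[-1,1]$, with integral one. Consider the local mass
\[
Q=\frac{\sqrt K}L\int_I\int_\R h\,\psi\big(h(x-x_0)\big)\,|\Psi(x,M)|^2\dd x\,\frac{\mathrm dM}M.
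\]
We have $Q\le H^{-1}\max_{\mathcal B_I}|\Psi|^2$. Thus $Q\le2/\ell$ on the event in question. Expanding the square gives
\[
Q=\frac1L\sum_{m,n\in\cN}\lambda(m)\lambda(n)\,e\big((n-m)x_0\big)\,\widehat\psi\Big(\frac{n-m}h\Big)\,b_\nu(m,n),
\]
where
\[
b_\nu(m,n)=\sqrt K\int_Iw_\nu(m/M)\,w_\nu(n/M)\,\frac{\mathrm dM}M.
\]
From~\eqref{eq:w} and $L\ge H$ we get $b^*(m,n)\ll\kappa((n-N')/L)$. Write $Q=Q_0+Q_1$, where $Q_0$ collects the terms with $m=n$.

\step{Estimate for $Q_1$.} The terms with $m>n$ are the complex conjugates of those with $m<n$, and $|\widehat\psi|\ll\kappa$. Lemma~\ref{lem:off} yields
\[
\Eo Q_1^2\ll\frac{hL}{L^2}=\frac1{\ell^2}.
\]

\step{Estimate for $Q_0$.} The substitution $u=t/M$ gives
\[
b_\nu(t,t)=\sqrt K\int_{t/(N'+L)}^{t/N'}w_\nu(u)^2\,\frac{\mathrm du}u.
\]
This is a difference of two increasing functions of $t$, each bounded by
\[
\sqrt K\int_0^\infty w_\nu(u)^2\,\frac{\mathrm du}u=\sqrt K\,\ee^\nu\nu^{-\nu}\Gamma(\nu)\ll1.
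\]
So its total variation is $O(1)$. By~\eqref{eq:w}, $\mu_\nu:=L^{-1}\int_\cN b_\nu(t,t)\dd t\asymp1$. Apply~\eqref{eq:diag} with $B=\ell^2\le K$. Since $\log^2K/K\ll\log^2B/B$, we obtain
\[
\Eo(Q_0-\mu_\nu\rho_B)^2\ll\frac{\log^2\ell}{\ell^2}+\frac{\Theta(N',L)}{\ell H}.
\]

\step{Completing the proof.} By~\eqref{eq:rho}, we have $\rho_B>1/(8\log\ell)$ outside an event of probability $O(\ell^{-2}\log^2\ell)$. If also $Q\le2/\ell$ and $\ell_0$ is large, then $|Q-\mu_\nu\rho_B|\gg1/\log\ell$. Chebyshev's inequality and the two estimates above give the claim.
\end{proof}

\section{Auxiliary lemmas}\label{sec:aux}

We use three published results. The first is Petersson's formula~\cite[Section~2]{ILS}:
\begin{equation}\label{eq:Pet}
\sum_{f\in\cH_k}\omega_f\lambda_f(m)\lambda_f(n)=\mathbf 1_{m=n}+2\pi i^{k}\sum_{d\ge1}\frac{S(m,n;d)}d\,J_{k-1}\Big(\frac{4\pi\sqrt{mn}}d\Big),
\end{equation}
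where $S(m,n;d)$ is the Kloosterman sum and $J_{k-1}$ is the Bessel function. The second is its consequence~\cite[Corollary~2.2]{ILS}:
\begin{equation}\label{eq:Pet1}
\sum_{f\in\cH_k}\omega_f\lambda_f(m)\lambda_f(n)=\mathbf 1_{m=n}+O_\eps\big((mn)^{1/4+\eps}k^{-5/6}\big).
\end{equation}
The third follows from the asymptotic formula of Lau and Wu~\cite{LW} for the moments of $\mathcal L_f$:
\begin{equation}\label{eq:LW}
\sum_{f\in\cH_k}\omega_f\mathcal L_f^s\ll_s1\qquad\text{for each fixed }s\in\R.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:orth}]
We sum the Bessel functions over the weight, as in~\cite[Section~8]{ILS}. Let $F$ be smooth and supported in $[1/2,3]$. Write $F(u)=\int\widehat F(t)e(ut)\dd t$, so that $|\widehat F(t)|\ll\|F\|_{C^6}(1+|t|)^{-6}$. The expansion $\ee^{\pm ix\cos\theta}=\sum_{j\in\Z}(\pm i)^jJ_j(x)\ee^{ij\theta}$ gives
\[
\sum_{k\text{ even}}i^kF\Big(\frac{k-1}K\Big)J_{k-1}(x)=-\int_\R\widehat F(t)\sin\Big(x\cos\frac{2\pi t}K\Big)\dd t.
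\]
With $v=x(1-\cos(2\pi t/K))$, the sine equals $\sin x-v\cos x+O(x^2t^4/K^4)$. The first two terms integrate to zero, because $F$ vanishes at $0$ and at $\pm1/K$. The sine is also bounded by one. Hence the sum is
\[
\ll\|F\|_{C^6}\min\{1,x^2/K^4\}.
\]
Insert this in~\eqref{eq:Pet}, and use $|S(m,n;d)|\le d$ and $\sum_d\min\{1,X^2/d^2\}\ll X$ for $X>0$. We get
\begin{equation}\label{eq:avPet}
\sum_{k\text{ even}}F(\nu/K)\Big(\sum_{f\in\cH_k}\omega_f\lambda_f(m)\lambda_f(n)-\mathbf 1_{m=n}\Big)\ll\|F\|_{C^6}\frac{\sqrt{mn}}{K^2}.
\end{equation}

Taking $F=G$ and $m=n=1$ shows that the normalizing constant of $\Po$ is $\sum_kG(\nu/K)+O(K^{-2})\asymp K$. Now expand the square in the lemma. Apply~\eqref{eq:avPet} with $F(u)=G(u)c_{Ku}(m)\overline{c_{Ku}(n)}$, whose $C^6$-norm is $\ll c^*(m)c^*(n)$. The diagonal terms give $1+o(1)$ times a weighted average of $S_\nu$, and the errors add up to $O(\mathcal R)$.
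\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
We have $|\cH(K)|\asymp K^2$ and $\omega_f\mathcal L_f\asymp1/K$. Hence $\Eo[\mathbf 1_{\mathcal A}\mathcal L_f]\ll\PP[\mathcal A]$, and the two sides are comparable if $G=1$ on $[3/4,2]$. By the Cauchy--Schwarz inequality,
\[
\Po[\mathcal A]^2\le\Eo[\mathbf 1_{\mathcal A}\mathcal L_f]\;\Eo\mathcal L_f^{-1}.
\]
Also $\mathbf 1_{\mathcal A}\mathcal L_f\le A\mathbf 1_{\mathcal A}+A^{-8}\mathcal L_f^9$. Both claims now follow from~\eqref{eq:LW}. The argument for a single weight is the same, since $\sum_{f\in\cH_k}\omega_f=1+o(1)$ by~\eqref{eq:Pet1}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:off}]
By~\eqref{eq:Hecke}, the sum equals $\sum_qc_\nu(q)\lambda(q)$, where $q\le16N^2$ and
\[
c^*(q)\ll W(q):=\sum_{\substack{uv=q,\ u<v\\ d:\ du,dv\in\cN}}\kappa\Big(\frac{dv-N'}L\Big)\kappa\Big(\frac{d(v-u)}h\Big).
\]
We claim that
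\begin{equation}\label{eq:W}
\sum_qW(q)\ll hL,\qquad W(q)\ll1.
\end{equation}
These bounds give $S_\nu\ll hL$ and $\mathcal R\ll K^{-3}N^2(hL)^2\le hL$. So the lemma follows from Lemma~\ref{lem:orth}.

\step{First bound in~\eqref{eq:W}.} Fix $d$. The sum of the first factor over $v$ is $\ll1+L/d\le(L/d)(1+d/h)$, because $h\le L$. The sum of the second factor over $v-u\ge1$ is $\ll\min\{h/d,(h/d)^4\}$. The product is $\ll hL/d^2$, which is summable over $d$.

\step{Second bound in~\eqref{eq:W}.} Put $d_0=N/\sqrt q\ge\frac14$. Every $d$ in the sum satisfies $d\asymp d_0$. For fixed $u,v$ we have $v\ge N/d_0$, so the sum of the first factor over $d$ is
\[
\ll1+L/v\le1+Ld_0/N\le1+d_0/h.
\]
Next, $(v-u)^2=(u+v)^2-4q$, where $u+v$ is an integer greater than $2\sqrt q$. Distinct factorizations of $q$ therefore have values of $(v-u)^2$ that differ by at least $4\sqrt q$. Number the factorizations $j=0,1,\dots$ in increasing order of $v-u$. Since $h^2\le hL\le N$, the $j$-th one satisfies
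\[
\frac{d_0^2(v-u)^2}{h^2}\ge\frac{d_0^2}{h^2}+\frac{4jd_0N}{h^2}\ge\frac{d_0^2}{h^2}+j.
\]
Thus
\[
W(q)\ll\Big(1+\frac{d_0}h\Big)\sum_{j\ge0}\Big(1+\frac{d_0^2}{h^2}+j\Big)^{-2}\ll1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diag}]
Extend $b_\nu$ by zero outside $\cN$. By~\eqref{eq:Hecke}, $\lambda(n)^2=\sum_{a\mid n}\lambda(a^2)$. The expression inside the modulus in~\eqref{eq:diag} is therefore
\[
\sum_a\lambda(a^2)\Big(\beta_\nu(a)-\mu_\nu\frac{\lfloor B/a\rfloor}B\Big),\qquad \beta_\nu(a)=\frac1L\sum_{d\ge1}b_\nu(ad).
\]
We compare both terms in the bracket with $\mu_\nu/a$, noting that $\mu^*\ll1$.

First, $|\lfloor B/a\rfloor/B-1/a|\le\min\{1/B,1/a\}$, and the squares of these numbers have sum $O(1/B)$. Second, bounded variation gives $\beta_\nu(a)=\mu_\nu/a+O(1/L)$, so the range $a\le L$ contributes $O(1/L)$ to the sum of squares. For $a>L$ we use $\sum_{a>L}a^{-2}\ll1/L$ and $\beta_\nu(a)\ll1/L$. The latter gives
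\[
\sum_{a>L}\beta_\nu(a)^2\ll\frac1L\sum_a|\beta_\nu(a)|\ll\frac{\Theta(N',L)}L.
\]
Altogether $S_\nu\ll1/B+\Theta(N',L)/L$. Since $\sum_{a\mid n}a\ll n\log(2n)$, we also have $\mathcal R\ll K^{-3}(N\log K+B)^2\ll K^{-1}\log^2K$. Lemma~\ref{lem:orth} gives~\eqref{eq:diag}.

To prove~\eqref{eq:rho}, keep only the primes in the definition of $\rho_B$:
\[
\rho_B\ge\frac{\pi(B)}B+\frac1B\sum_{p\le B}\lambda(p^2)\ge\frac1{2\log B}+\frac1B\sum_{p\le B}\lambda(p^2).
\]
By Lemma~\ref{lem:orth}, the last term has second moment $\ll1/B+B^2/K^3\ll1/B$. Chebyshev's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unpaired}]
Repeated use of~\eqref{eq:Hecke} writes $\lambda(n_1)\cdots\lambda(n_r)$ as a sum of $O(K^\eps)$ terms $\lambda(q)$. In each of them, $n_1\cdots n_r/q$ is the square of an integer. As $|\mathcal T|\ll N\Delta^3$ and $\sqrt q\ll N^2$, we have
\[
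\mathcal R\ll K^{-3+\eps}N^4\Delta^6\ll K^{-1/2}.
\]
Moreover $S_\nu\ll K^\eps N^{-2}P$, where $P$ is the number of pairs $\mathbf n,\mathbf n'\in\mathcal T$ whose $2r$ entries have a square product.

Let $s(m)$ be the product of the primes that divide $m$ to an odd power. Fix $\mathbf n$, suppose by symmetry that $n_1$ occurs in it only once, and put $s=s(n_1\cdots n_r)$. A prime factor of $s(n_1)$ divides either $s$ or one of the non-zero differences $n_j-n_1$. Hence $s\ge s(n_1)/\Delta^3$.

If $(\mathbf n,\mathbf n')$ is counted by $P$, then $s$ divides $n_1'\cdots n_r'$. So some $n_j'$ is a multiple of a divisor of $s$ that is at least $s^{1/4}$. This leaves $O(K^\eps Ns^{-1/4}\Delta^3)$ choices for $\mathbf n'$. Since
\[
\sum_{n\le4N}s(n)^{-1/4}\le\sum_{m\ge1}\ \sum_{t\le4N/m^2}t^{-1/4}\ll N^{3/4},
\]
we obtain $P\ll K^\eps N^{7/4}\Delta^7$. Therefore $S_\nu\ll K^{7/90-1/8+\eps}\ll K^{-1/25}$, and Lemma~\ref{lem:orth} applies.
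\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:single}]
By~\eqref{eq:Pet1}, for coefficients supported on $q\le16N^2$, the upper bound of Lemma~\ref{lem:orth} holds for $\Po_k$ with $\mathcal R$ replaced by
\[
\mathcal R'=K^{-5/6+\eps}N\Big(\sum_q|c_\nu(q)|\Big)^2.
\]
All the linear forms in the $\lambda(q)$ that arise in the cases listed have this support, and the bounds for $S_\nu$ are unchanged. It remains to bound $\sum_q|c_\nu(q)|$. In Lemma~\ref{lem:off}, after dividing the form by $H$, this sum is $O(H)$ by~\eqref{eq:W}. In Lemma~\ref{lem:diag} it is $O(K^\eps)$. In Lemma~\ref{lem:unpaired} with $r=2$ it is $O(K^\eps\Delta)$. Since $H\le\Delta$, in all three cases
\[
\mathcal R'\ll K^{-5/6+51/100+1/45+\eps}\ll K^{-1/4}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{FK} H.~Flasche and Z.~Kabluchko, \emph{Real zeroes of random analytic functions associated with geometries of constant curvature}, arXiv:1802.02390 (2018).

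\bibitem{GRS} A.~Ghosh, A.~Reznikov and P.~Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013), 1515--1568.

\bibitem{GS} A.~Ghosh and P.~Sarnak, \emph{Real zeros of holomorphic Hecke cusp forms}, J. Eur. Math. Soc. 14 (2012), 465--487.

\bibitem{HS} R.~Holowinsky and K.~Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. 172 (2010), 1517--1528.

\bibitem{IM} I.~A.~Ibragimov and N.~B.~Maslova, \emph{On the expected number of real zeros of random polynomials I}, Theory Probab. Appl. 16 (1971), 228--248.

\bibitem{ILS} H.~Iwaniec, W.~Luo and P.~Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000), 55--131.

\bibitem{Kh} R.~Khan, \emph{On the fourth moment of holomorphic Hecke cusp forms}, Ramanujan J. 34 (2014), 133--141.

\bibitem{LW} Y.-K.~Lau and J.~Wu, \emph{A density theorem on automorphic $L$-functions and some applications}, Trans. Amer. Math. Soc. 358 (2006), 441--472.

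\bibitem{LMR} S.~Lester, K.~Matom\"aki and M.~Radziwi\l\l, \emph{Small scale distribution of zeros and mass of modular forms}, J. Eur. Math. Soc. 20 (2018), 1595--1627.

\bibitem{LS} W.~Luo and P.~Sarnak, \emph{Mass equidistribution for Hecke eigenforms}, Comm. Pure Appl. Math. 56 (2003), 874--891.

\bibitem{Ma} K.~Matom\"aki, \emph{Real zeros of holomorphic Hecke cusp forms and sieving short intervals}, J. Eur. Math. Soc. 18 (2016), 123--146.

\bibitem{RSD} F.~K.~C.~Rankin and H.~P.~F.~Swinnerton-Dyer, \emph{On the zeros of Eisenstein series}, Bull. London Math. Soc. 2 (1970), 169--170.

\bibitem{Ru} Z.~Rudnick, \emph{On the asymptotic distribution of zeros of modular forms}, Int. Math. Res. Not. (2005), no.~34, 2059--2074.

\bibitem{Ze} P.~Zenz, \emph{Quantum variance for holomorphic Hecke cusp forms on the vertical geodesic}, preprint (2021).

\end{thebibliography}

\end{document}
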